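\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{eg}[subsubsection]{Example}
\newcommand{\pp}[1]{\subsubsection{\textbf{\upshape #1}}}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\isomto}{\xrightarrow{\ \sim\ }}
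\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Moduli of wild covers and the K\"unneth formula for the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harbater constructed a fine moduli space for the pointed Galois covers of an
affine curve in characteristic $p$ whose group is a $p$-group. We construct such
a space, an inductive limit of affine schemes of finite type, for every finite
group and every connected variety, as well as for smooth families. We deduce that
the K\"unneth formula for the \'etale fundamental group holds for two varieties
in characteristic $p$ exactly when one of them has no nonconstant function, give
the analogous criterion for a change of the base field, and extend the purity of
$p$-rank strata to arbitrary finite groups. The main step is a finiteness theorem
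for algebraic power series, which we derive from Keel's semiampleness theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\numberwithin{equation}{subsection}

\subsection{Moduli of covers in characteristic $p$}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a
connected $k$-variety with a base point $o$, and let $G$ be a finite group. When
$p$ divides the order of $G$, the \'etale $G$-covers of $X$ may move in families,
as the covers $z^p-z=cx$ of the affine line do. One is led to ask for a space
that represents the functor
\[
\cH\colon S\mapsto
\{\text{$G$-torsors over $X\times S$ trivialized along $o\times S$}\}/\cong,
\]
whose $k$-points are the continuous homomorphisms $\pi_1(X,o)\to G$.

For an affine curve and a $p$-group, Harbater \cite{Har80} represented $\cH$ by
an inductive limit of affine spaces. Zhang \cite{Zha19} extended the construction
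to extensions of a cyclic group by a $p$-group and obtained partial results for
other groups with a normal Sylow $p$-subgroup. Parameter spaces for wild germs
appear in \cite{FM02,Pri02}. For the parallel problem over $k(\!(t)\!)$, Tonini
and Yasuda built moduli stacks for extensions of a tame cyclic group by a
$p$-group \cite{TY20} and, for general $G$, a moduli space up to stratification
\cite{TY23}. The fine moduli spaces in these works come from Artin--Schreier
theory by induction on a normal $p$-subgroup. This leaves out the nonabelian
simple groups of order divisible by $p$, all of which occur already over $\bA^1$
by \cite{Ray94}. We know of no earlier construction for such a group.

We solve the problem for all $G$ and all $X$, of any dimension and with any
singularities. By Theorem~\ref{main},
\begin{equation}\label{intro-main}
\textstyle\cH\cong\varinjlim_{n}M_n,
\end{equation}
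where the $M_n$ are \emph{affine} $k$-schemes of finite type and the transition
maps are finite and radicial, so closed immersions after perfection. The same
holds for a smooth family of pointed varieties over any affine base of
characteristic $p$. In contrast to Harbater's spaces, the $M_n$ are not given
explicitly.

\subsection{The K\"unneth formula and change of the base field}
For connected $k$-varieties $X$ and $Y$ and an algebraically closed field
$K\supsetneq k$, consider the maps
\begin{equation}\label{intro-maps}
\pi_1(X\times Y)\to\pi_1(X)\times\pi_1(Y)
\qquad\text{and}\qquad \pi_1(X_K)\to\pi_1(X).
\end{equation}
Grothendieck showed that both are isomorphisms if $X$ is proper and that both
fail to be so for affine lines \cite[X.1.7, X.1.8, X.1.10]{SGA1}. The general
results without properness concern quotients of $\pi_1$: see \cite{Org03,HHW23}
for the prime-to-$p$ quotient and \cite{Tame26} for the tame one. The $X$ for
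which the second map is always an isomorphism are called $\pi_1$-proper in
\cite[\S4.1]{Ked19}.

The affineness in \eqref{intro-main} determines exactly when
\eqref{intro-maps} are isomorphisms. By Theorems~\ref{kunneth}
and~\ref{base-change},
\begin{align*}
\pi_1(X\times Y)\isomto\pi_1(X)\times\pi_1(Y)
&\quad\Longleftrightarrow\quad \cO(X)=k\ \text{ or }\ \cO(Y)=k,\\
\pi_1(X_K)\isomto\pi_1(X)&\quad\Longleftrightarrow\quad \cO(X)=k.
\end{align*}
Thus, the Artin--Schreier covers $z^p-z=f\cdot g$ detect every failure. For
instance, simple connectedness is preserved by products and by extension of the
base field, see Corollary~\ref{simply-connected}.

The relative form of \eqref{intro-main} has content even for smooth proper
families. In Theorem~\ref{purity}, we show that the strata of the base on which
the number of $G$-covers of a geometric fiber is constant are relatively affine.
For $G=\bZ/p\bZ$ and a family of curves or of abelian varieties, this is the
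known purity of the $p$-rank stratification (compare with \cite{NVW10}).

\subsection{Bounded algebraic power series}
A pointed cover has good reduction at a valuation exactly when the Taylor series
of its functions at the base point have bounded coefficients. Eisenstein's
theorem and its refinements \cite{DvdP92} give sufficient conditions for an
algebraic power series to be bounded. We need a condition that is also necessary,
and in characteristic $p$ we find one in Theorem~\ref{eisenstein}: for an
algebraic $\varphi\in K[\![x_1,\dots,x_n]\!]$, there are
$f_1,\dots,f_m\in K$ such that, for every discrete valuation $v$,
\[
\text{$\varphi$ is bounded at $v$}\quad\Longleftrightarrow\quad
v(f_1),\dots,v(f_m)\ge0.
\]
In one variable, $\varphi$ defines a pointed curve with a cotangent vector $dx$,
and we read off boundedness from the cotangent line of the stable model. This
line bundle is semiample in characteristic $p$ by a theorem of Keel
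\cite{Kee99}, and its sections give the $f_i$.

Such $f_i$ are the coordinates on our moduli spaces. We assemble them by proper
descent and by Koll\'ar's quotients by finite equivalence relations
\cite{Kol12}. The strategy of combining Keel's work with descent to build a
moduli space up to Frobenius is due to Bhatt and Scholze \cite{BS17}, who used it
for the Witt vector affine Grassmannian.

\subsection{Notation and conventions}\label{conv}
We fix a prime $p$ and a finite group $G$. All schemes are $\bF_p$-schemes. A
\emph{variety} is a reduced, separated scheme of finite type over an
algebraically closed field. We set $\cO(S):=\Gamma(S,\cO_S)$, write $S_\perf$
for the perfection of $S$, and recall that universal homeomorphisms become
isomorphisms after perfection \cite[Lemma 3.8]{BS17}. For a functor on schemes,
we write its value on a ring for its value on the spectrum.

We abbreviate ``discrete valuation ring'' to DVR and denote uniformizers by
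$\varpi$. A DVR \emph{of} a field $K$ is one with fraction field $K$. A DVR
\emph{over} $K$ is a DVR $V$ with an embedding $K\subset\Frac(V)$. We will use
the following standard fact.
\begin{itemize}
\item[($*$)] If $K$ is a finitely generated extension of a field $k_0$ and
$R\subset K$ is a finitely generated $k_0$-subalgebra, then the integral closure
of $R$ in $K$ is finite over $R$ and is the intersection of the DVRs of $K$ that
contain $R$.
\end{itemize}
Indeed, this closure is $\cO(P)$ for a normal, projective $R$-scheme $P$ with
function field $K$.

\numberwithin{equation}{subsubsection}

\section{Algebraic power series}

We begin with the finiteness theorem for power series. In \S\ref{sec-cotangent},
we express boundedness in terms of a stable curve. In \S\ref{sec-eisenstein}, we
combine this with Keel's theorem and pass to several variables.

\subsection{Boundedness and the cotangent line of a stable curve}
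\label{sec-cotangent}
The goal here is Lemma~\ref{koebe}, which compares two lattices in the cotangent
line at a point of a curve. We first fix terminology.

\pp{Bounded series}\label{bounded}
For a DVR $V$ of a field $F$, a series in $F[\![x_1,\dots,x_n]\!]$ is
\emph{$V$-bounded} if it lies in $V[\![x_1,\dots,x_n]\!][\frac1\varpi]$. Such
series form an $F$-algebra. Boundedness is unaffected by replacing $V$ by a DVR
that dominates it.

\pp{Stable pointed curves}\label{stable}
For $2g-2+r>0$, the stack $\Mbar_{g,r}$ of stable $r$-pointed curves of genus $g$
is proper over $\bF_p$ \cite{Knu83}. Let $(\cC,\Sigma)$ be such a curve over a DVR
$V$, with $\Sigma$ the sum of the marked sections and with smooth generic fiber.
The line bundle $\omega_{\cC/V}(\Sigma)$ is ample. \'Etale locally it is generated
\begin{itemize}
\item by a form $ds$ with $s$ regular, near an unmarked smooth point;
\item by $ds/s$, near a marked section $s=0$ or near a node $st=b$.
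\end{itemize}
We let $\psi$ be the line bundle on $\Mbar_{g,r}$ given by the cotangent line at
the first marked point.

\begin{lem}\label{koebe}
Let $V$ be a DVR of $F$, let $(\cC,\Sigma)$ be a stable pointed curve over $V$
with smooth generic fiber $C$, and let $e$ be a marked section. Suppose that
$F(C)=F(x,\varphi)$, where $x$ has a simple zero at $e$ and $\varphi$ is regular
at $e$, and that $\Sigma_F$ consists precisely of the zeros of $x$, the poles of
$x$, and the poles of $\varphi$. The expansion of $\varphi$ at $e$ in powers of
$x$ is $V$-bounded if and only if
\[
e^*\omega_{\cC/V}\subset V\cdot dx\qquad\text{inside}\qquad
e^*\omega_{C/F}=F\cdot dx.
\]
\end{lem}

\begin{proof}
Let $O$ be the local ring of $\cC$ at the closed point of $e$. It is regular,
$\varpi$ is prime in it, and no other marked section meets $\Spec(O)$. Hence the
divisor of $x$ on $\Spec(O)$ is the sum of $e$ and of a multiple of the divisor
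of $\varpi$. In other words, for some $a\in F^\times$, the function $y:=x/a$
generates the ideal of $e$. Similarly, $\varphi$ has no horizontal pole on
$\Spec(O)$, so
\[
\textstyle\varphi\in O[\frac1\varpi]\subset V[\![y]\!][\frac1\varpi].
\]
Since $e^*\omega_{\cC/V}=V\cdot dy=a^{-1}V\cdot dx$, we need to show that
$\varphi$ is bounded if and only if $a^{-1}\in V$. If $a^{-1}\in V$, then
$V[\![y]\!]\subset V[\![x]\!]$, so $\varphi$ is bounded.

Conversely, suppose that $\varphi\in V[\![x]\!][\frac1\varpi]$. Expansion at $e$
then embeds $F(C)$ into $Q:=\Frac(V[\![x]\!])$. The derivation
$\theta:=x\frac{d}{dx}$ preserves $V[\![x]\!]$, and $ds=\theta(s)\frac{dx}x$ for
$s\in F(C)$. By Serre vanishing, for some $m>0$ the restriction of the global
sections of $\omega_{\cC/V}(\Sigma)^{\otimes m}$ to the divisor $2e$ is
surjective. As $\frac{dy}y=\frac{dx}x$, this supplies a global section
\[
\textstyle\eta=h\cdot(\frac{dx}{x})^{\otimes m}
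\qquad\text{with}\qquad h\in F(C),\quad h\equiv a^{-1}x \bmod x^2F[\![x]\!].
\]
It suffices to prove that $h\in V[\![x]\!]$. This ring is normal, so we fix a
height one prime $\fq$ and show that $h$ lies in $W:=V[\![x]\!]_\fq$. We have
$\theta(W)\subset W$. By properness, $\Spec(Q)\to\cC$ extends to $\Spec(W)$; let
$c\in\cC$ be the image of the closed point.

If $\fq$ is neither $(\varpi)$ nor $(x)$, then $\varpi,x\in W^\times$ and
$\varphi\in W$. Thus, $c$ lies in $C\setminus\Sigma_F$. Near $c$ we may write
$\eta=u\,(ds)^{\otimes m}$ with $u,s\in\cO_{\cC,c}\subset W$, so
$h=u\,\theta(s)^m\in W$.

If $\fq$ is $(\varpi)$ or $(x)$, then $\theta$ preserves the maximal ideal of
$W$. Its unique extension to the strict Henselization $W'$ does the same, so
\[
\theta(s)\in W'\ \text{ for }s\in W'\qquad\text{and}\qquad
\theta(s)/s\in W'\ \text{ for }s\in\Frac(W')^\times.
\]
The map $\Spec(W')\to\cC$ lifts to any \'etale neighborhood of $c$. By the
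description of the local generators in \S\ref{stable}, the element $h$ is
therefore of the form $u\,\theta(s)^m$ with $u,s\in W'$, or
$u\,(\theta(s)/s)^m$ with $u\in W'$. In both cases, $h\in W'\cap Q=W$.
\end{proof}

\subsection{The valuations at which an algebraic series is bounded}
\label{sec-eisenstein}
Lemma~\ref{koebe} holds in any characteristic. The following input, which fails
in characteristic $0$, turns it into Theorem~\ref{eisenstein}.

\begin{thm}[Keel]\label{keel}
For $r\ge2$ with $2g-2+r>0$, some positive power of the line bundle $\psi$ on the
$\bF_p$-stack $\Mbar_{g,r}$ is generated by its global sections.
\end{thm}

\begin{proof}
If $(g,r)=(0,3)$, then the stack is a point. Otherwise, forgetting the first
marked point identifies it with the universal curve $\pi$ over $\Mbar_{g,r-1}$
and identifies $\psi$ with $\omega_\pi(\Sigma)$, see \cite{Knu83}. By
\cite[Theorem 0.4]{Kee99}, this line bundle is semiample in positive
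characteristic. Semiampleness is insensitive to extension of the base field.
\end{proof}

\begin{thm}\label{eisenstein}
Let $K$ be a field of characteristic $p$ and let
$\varphi\in K[\![x_1,\dots,x_n]\!]$ be algebraic over $K(x_1,\dots,x_n)$. There
is a finitely generated subring $A\subset K$ such that, for every DVR $V$
over~$K$,
\[
\text{$\varphi$ is $V$-bounded}\qquad\text{if and only if}\qquad A\subset V.
\]
\end{thm}

\begin{proof}
We may replace $K$ by a finite normal extension $K'$. Indeed, suppose that
$f_1,\dots,f_m\in K'$ generate a ring that works over $K'$, and let $A$ be
generated by the coefficients of their minimal polynomials over $K$. Every $V$
over $K$ is dominated by a DVR $V'$ over $K'$. If $\varphi$ is $V$-bounded, then,
by composing the embedding of $K'$ with its $K$-automorphisms, we see that all
the conjugates of the $f_i$ lie in $V'$, so $A\subset V$. Conversely, if
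$A\subset V$, then the $f_i$ are integral over $V$, so they lie in $V'$, and
$\varphi$ is bounded.

Suppose that $n=1$. The field
$\overline K(x,\varphi)\subset\overline K(\!(x)\!)$ is the function field of a
smooth, projective curve $C$, and the $x$-adic valuation gives a point $e$ of $C$
at which $x$ has a simple zero. Let $\Sigma$ consist of the zeros of $x$, the
poles of $x$, and the poles of $\varphi$, ordered with $e$ first. After enlarging
$K$, the curve, the points of $\Sigma$, and the functions $x$ and $\varphi$ are
defined over $K$, and $K(C)=K(x,\varphi)$. We have $r:=\#\Sigma\ge2$. If
$(C,\Sigma)$ is not stable, then $C$ is rational with coordinate $x$ and
$\varphi$ is a polynomial, so $A=\bF_p$ works.

Otherwise, $(C,\Sigma)$ is a $K$-point of $\Mbar_{g,r}$. By Theorem~\ref{keel},
we may choose sections $s_1,\dots,s_m$ that generate $\psi^{\otimes N}$ for some
$N>0$. We define $f_i\in K$ by
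\[
s_i(C,\Sigma)=f_i\cdot(dx)^{\otimes N}
\qquad\text{and set}\qquad A:=\bF_p[f_1,\dots,f_m].
\]
To test the claim for a given $V$, we may enlarge $V$ and so assume that
$(C,\Sigma)$ has a stable model $\cC$ over $V$. The $f_i\cdot(dx)^{\otimes N}$
then generate $(e^*\omega_{\cC/V})^{\otimes N}$. Thus, $A\subset V$ if and only
if $e^*\omega_{\cC/V}\subset V\cdot dx$, and Lemma~\ref{koebe} concludes the case
$n=1$.

For general $n$, we introduce variables $u=(u_1,\dots,u_n)$ and restrict to the
generic line:
\[
\Phi:=\varphi(tu_1,\dots,tu_n)\in K[u][\![t]\!].
\]
This series is algebraic over $K(u)(t)$, so the settled case gives
$f_1,\dots,f_m\in K(u)$ that detect its boundedness. It is bounded for every
height one localization of $K[u]$, so $f_i\in K[u]$. Let $A\subset K$ be
generated by the coefficients of the $f_i$. For a DVR $V$ over $K$, the ring
$V':=V[u]_{(\varpi)}$ is a DVR over $K(u)$. The series $\varphi$ is $V$-bounded
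if and only if $\Phi$ is $V'$-bounded. This happens if and only if all the $f_i$
lie in $V'$, that is, if and only if $A\subset V$.
\end{proof}

\section{The moduli of pointed torsors}

We turn to the functor $\cH$. After collecting its formal properties in
\S\ref{sec-formal}, we use Theorem~\ref{eisenstein} in \S\ref{sec-reduction} to
describe where a pointed torsor has good reduction. In \S\ref{sec-affine}, we
deduce that $\cH$ is ind-affine.

\subsection{Descent and rigidity for pointed torsors}\label{sec-formal}
The main point of this preliminary section is that two pointed torsors agree on
a closed locus of the parameter scheme, see \S\ref{fiber-products}.

\pp{The setting}\label{setting}
We fix a base $B=\Spec(\Lambda)$ and a separated $B$-scheme $X$ of finite
presentation that has geometrically connected fibers and a section $o$. We assume
that either
\begin{enumerate}[label=(\Roman*)]
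\item $\Lambda=k$ is an algebraically closed field and $X$ is a $k$-variety; or
\item $X$ is smooth over $B$.
\end{enumerate}
In both cases, $X$ is $B$-flat with geometrically reduced fibers. For a
$B$-scheme $S$, we let $\cH(S)$ be the set of isomorphism classes of pairs
$(E,e)$, where $E$ is a $G$-torsor over $X_S$ and $e\colon S\to E$ lifts $o$.
Since the fibers of $X$ are connected, such pairs have no nontrivial
automorphisms. The group $G$ acts on $\cH$ by changing $e$, and $[\cH/G]$ is the
stack of all $G$-torsors over the $X_S$.

\pp{Descent}\label{descent}
We will use the following properties of $\cH$.
\begin{enumerate}[label=(\alph*)]
\item It is an \'etale sheaf and commutes with filtered direct limits of rings
\cite[\S8]{EGA}.
\item It sends finite universal homeomorphisms to bijections
\cite[IX.4.10]{SGA1}.
\item For a proper surjection $S'\to S$ of Noetherian schemes, $\cH(S)$ is the
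equalizer of $\cH(S')\rightrightarrows\cH(S'\times_SS')$, because finite \'etale
covers descend along proper surjections \cite[IX.4.12]{SGA1}.
\item For maps of $\Lambda$-algebras $R_1\to R\leftarrow R_2$, the first of which
is surjective,
\[
\cH(R_1\times_RR_2)\isomto\cH(R_1)\times_{\cH(R)}\cH(R_2).
\]
\end{enumerate}
For (d), note that tensoring with the flat $\Lambda$-algebra of an affine open of
$X$ preserves the fiber product. Finite projective modules patch along such fiber
products \cite[Th\'eor\`eme 2.2 iv)]{Fer03}, and hence so do finite locally free
algebras with a $G$-action and their sections. The torsor property may then be
checked on fibers.

\begin{lem}\label{closed}
Let $S$ be a Noetherian scheme, let $W\to S$ be flat and of finite type, with
geometrically reduced and geometrically connected fibers, and let $w$ be a
section. Let $I\to W$ be finite \'etale and let $i\colon S\to I$ lift $w$. The set
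$Z$ of those $s\in S$ for which $I_s\to W_s$ has a section through $i(s)$ is
closed. Over the reduced subscheme $Z$, the map $I_Z\to W_Z$ has a unique section
that extends $i$.
\end{lem}

\begin{proof}
Let $I_s^0$ be the connected component of $I_s$ through $i(s)$; it is
geometrically connected. Since $I\to S$ is flat with geometrically reduced
fibers, the union $I^0$ of the $I^0_s$ is open in $I$ \cite[15.6.5]{EGA}. A point
$s$ lies in $Z$ if and only if $I^0_s\to W_s$ has degree $1$. Hence
$S\setminus Z$ is the image of the open subscheme
$I^0\cap(w^*I\setminus i(S))$ of the \'etale $S$-scheme $w^*I$, and so is open.
The \'etale map $I^0_Z\to W_Z$ is an isomorphism on fibers, so it is an
isomorphism. Its inverse is the desired section, which is unique because the
fibers of $W$ are connected.
\end{proof}

\pp{Fiber products over $\cH$}\label{fiber-products}
For a Noetherian $S$ and $(E,e),(E',e')\in\cH(S)$, we apply Lemma~\ref{closed} to
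the scheme of torsor isomorphisms from $E$ to $E'$ and to the isomorphism over
$o$ that carries $e$ to $e'$. We find that the two pairs agree at the geometric
points of a closed subset and that they are isomorphic over the corresponding
reduced subscheme. In particular, by \S\ref{descent}~(b), two elements of
$\cH(S)$ that agree at all geometric points are equal.

When $B$ is Noetherian and $S$, $S'$ are $B$-schemes of finite type with maps to
$\cH$, we write
\[
S\times_\cH S'\subset S\times_BS'
\]
for the \emph{reduced} closed subscheme on which the two maps agree.

\begin{lem}\label{proper-constant}
For an algebraically closed field $\Omega$ that is a $\Lambda$-algebra and a
proper, connected $\Omega$-scheme $P$, every element of $\cH(P)$ comes from
$\cH(\Omega)$.
\end{lem}

\begin{proof}
By \cite[X.1.7]{SGA1}, we have
$\pi_1(X_\Omega\times P)\cong\pi_1(X_\Omega)\times\pi_1(P)$. The homomorphism to
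$G$ given by a pointed torsor is trivial on the second factor, so the torsor is
pulled back from $X_\Omega$. Its section $e$ is constant because $P$ is
connected.
\end{proof}

\subsection{A criterion for good reduction}\label{sec-reduction}
We now show that the extension of a pointed torsor from the generic point of a
regular parameter scheme is governed by finitely many functions. In this section,
we assume that $\Lambda$ is finitely generated over a perfect field. A
\emph{finitely generated $\Lambda$-field} is the function field of an integral
$B$-scheme of finite type.

\begin{lem}\label{taylor}
Suppose that $X$ is smooth over $B$, and let $V$ be a $\Lambda$-algebra that is a
DVR of $F$. Let $U\subset X_V$ be an affine open that contains $o$ and has an
\'etale map $(x_1,\dots,x_n)\colon U\to\bA^n_V$ sending $o$ to the origin. A pair
$(E,e)\in\cH(F)$ extends to $\cH(V)$ if and only if the image of the expansion map
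\[
\cO(E|_{U_F})\to\widehat\cO_{E,e}\cong F[\![x_1,\dots,x_n]\!]
\]
consists of $V$-bounded series.
\end{lem}

\begin{proof}
We write $x$ for $(x_1,\dots,x_n)$. If the pair extends to $(\mathcal E,e)$, then
$\mathcal E$ has completed coordinate ring $V[\![x]\!]$ along $e$ and
$\cO(E|_{U_F})=\cO(\mathcal E|_U)[\frac1\varpi]$, so the series are bounded.

For the converse, let $\kappa$ be the residue field of $V$ and let $O$ be the
local ring of $X_V$ at the generic point of the integral scheme $X_\kappa$. The
DVR $O':=V[\![x]\!]_{(\varpi)}$ dominates $O$ and has the same uniformizer. Its
residue field $\Frac(\kappa[\![x]\!])$ is separable over that of $O$, by the
excellence of $\cO_{X_\kappa,o}$. By assumption, $E$ has a point over
$\Frac(O')$. Thus, the function field of a component of $E$ has a valuation above
$O$ with ramification index $1$ and separable residue field extension. Since $E$
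is a torsor, it is unramified at $O$. By purity of the branch locus
\cite[X.3.1]{SGA1}, it extends over the regular scheme $X_V$. The point $e$ then
extends by the valuative criterion.
\end{proof}

\begin{prop}\label{criterion}
Let $K$ be a finitely generated $\Lambda$-field and let $\xi\in\cH(K)$. After
replacing $K$ by a finite extension, there is a finitely generated
$\Lambda$-subalgebra $A\subset K$ with the following property. For every regular,
integral, Noetherian $B$-scheme $P$ with a $\Lambda$-embedding of $K$ into its
function field,
\[
\text{$\xi$ extends to an element of $\cH(P)$}\qquad\text{if and only if}\qquad
A\subset\cO(P).
\]
\end{prop}

\begin{proof}
Write $\xi=(E,e)$ and suppose first that $X$ is smooth. Then $X_P$ is regular,
so, by purity of the branch locus, $\xi$ extends over $P$ if and only if it
extends over all the local rings of $P$ of dimension $1$. The condition
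$A\subset\cO(P)$ may be tested on the same rings. It therefore suffices to
consider $P=\Spec(V)$ for a DVR $V$.

Cover $B$ by finitely many opens $B_i=\Spec(\Lambda[\frac1{b_i}])$ such that
$o(B_i)$ has an affine open neighborhood $U_i\subset X_{B_i}$ with \'etale
coordinates that vanish along $o$. We only keep the $i$ for which $b_i$ is
nonzero in $K$; every $\Spec(V)$ under consideration maps to one of these $B_i$.
The $K$-algebra $\cO(E|_{(U_i)_K})$ is finitely generated, and the expansions of
its elements at $e$ are algebraic power series. We apply Theorem~\ref{eisenstein}
to the expansions of a set of generators. By Lemma~\ref{taylor}, we obtain a
finitely generated $\Lambda[\frac1{b_i}]$-subalgebra $A_i\subset K$ that has the
desired property for the $V$ in which $b_i$ is a unit. By ($*$), we may assume
that $A_i$ is integrally closed in $K$.

The pair $\xi$ extends over every DVR of $K$ that contains $A_j[\frac1{b_i}]$, so
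every such DVR contains $A_i$. Thus, ($*$) gives $A_i\subset A_j[\frac1{b_i}]$.
After multiplication by a power of $b_i$, the chosen generators of $A_i$
therefore lie in every $A_j$. The $\Lambda$-algebra $A$ that they generate, for
all $i$ together, satisfies $A[\frac1{b_i}]=A_i$ for every $i$. This settles the
smooth case.

It remains to treat case (I). By de Jong's theorem \cite[Theorem 4.1]{dJ96},
there is a proper surjection $X'=\bigsqcup_jX_j\to X$ from a finite disjoint
union of smooth, connected varieties. Choose a base point on each $X_j$ and
enlarge $K$ to lift these points to the pullback of $E$. The smooth case gives
algebras $A_j\subset K$, and we let $A$ be the algebra that they generate. Since
$P$ is normal, sections of finite \'etale $P$-schemes extend from the generic
point. Consequently, $A\subset\cO(P)$ if and only if the pullback of $E$ extends
over $X'_P$. This is certainly so if $\xi$ extends.

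For the converse, we observe that, for every $k$-scheme $W$ of finite type,
restricting $G$-torsors from $W_P$ to the generic fiber is fully faithful.
Indeed, we may assume that $W$ is reduced and connected and choose $w\in W(k)$.
An isomorphism over the generic fiber extends along $w\times P$ by normality, and
then it extends uniquely over $W_P$ by Lemma~\ref{closed}. We apply this to
$X'\times_XX'$ and to $X'\times_XX'\times_XX'$ to extend the descent datum of the
pullback of $E$. By \cite[IX.4.12]{SGA1}, the torsor $E$ extends over $X_P$, and
$e$ extends by normality.
\end{proof}

\subsection{The ind-affineness of the moduli functor}\label{sec-affine}
We are ready to build the schemes $M_n$. Until the statement of
Theorem~\ref{main}, we continue to assume that $\Lambda$ is finitely generated
over a perfect field.

\begin{defn}
Let $Y$ be an affine $B$-scheme of finite type. A map $Y\to\cH$ is \emph{finite}
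if the projection $Y\times_\cH S\to S$ is finite for every map $S\to\cH$ from an
affine $B$-scheme of finite type. A \emph{chart} is a finite map $M\to\cH$ that is
injective on geometric points.
\end{defn}

\begin{prop}\label{finite-maps}
Let $K$ be a finitely generated $\Lambda$-field and let $\xi\in\cH(K)$. After
replacing $K$ by a finite extension, $\xi$ factors through a finite map $Y\to\cH$
with $Y$ integral.
\end{prop}

\begin{proof}
Let $A\subset K$ be as in Proposition~\ref{criterion}; its property persists when
we enlarge $K$. We apply \cite[Theorem 4.1]{dJ96} to a projective $A$-scheme with
function field $K$. After a finite extension of $K$, we get a regular, integral,
proper $A$-scheme $P$ with function field $K$. By the choice of $A$, our $\xi$
extends over $P$.

The ring $R:=\cO(P)$ is finite over $A$, and $P\to Y:=\Spec(R)$ is a proper
surjection with geometrically connected fibers. By Lemma~\ref{proper-constant},
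the two pullbacks of $\xi$ to $P\times_YP$ agree at geometric points. By
\S\ref{fiber-products} and \S\ref{descent}~(c), it follows that $\xi$ descends to
a map $Y\to\cH$.

To see that this map is finite, let $S\to\cH$ be a map from an affine $B$-scheme
of finite type and set $Z:=Y\times_\cH S$. Let $D\subset\cO(Z)$ be the image of
$\cO(S)$, choose an $R$-algebra surjection
\[
R_1:=R[z_1,\dots,z_l]\twoheadrightarrow\cO(Z),\qquad\text{and set}\qquad
R_0:=R_1\times_{\cO(Z)}D\subset R_1.
\]
The elements of $\cH(R_1)$ and $\cH(D)$ that come from $Y$ and $S$ agree over
$\cO(Z)$. By \S\ref{descent}~(d) and (a), the first one therefore descends to a
finitely generated $\Lambda$-subalgebra $R_0'\subset R_0$. In particular, $\xi$
extends over every DVR of $K(z_1,\dots,z_l)$ that contains $R_0'$. By
Proposition~\ref{criterion}, each of these DVRs contains $A$. By ($*$), the
elements of $A$, and so also those of $R$, are integral over $R_0$. Their images
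in $\cO(Z)$ are then integral over $D$. Since they generate $\cO(Z)$ as a
$D$-algebra, $Z\to S$ is finite.
\end{proof}

\begin{lem}\label{quotient}
Every finite map $Y\to\cH$ with $Y$ reduced factors through a chart.
\end{lem}

\begin{proof}
The scheme $Y\times_\cH Y$ is a set-theoretic equivalence relation on $Y$ whose
two projections are finite. By \cite[Theorem 6]{Kol12}, such a relation on a
scheme of finite type over a Noetherian $\bF_p$-scheme has a geometric quotient:
a finite map $Y\to M$ that is the categorical quotient and whose geometric fibers
are the equivalence classes. Here $M$ is affine by Chevalley's theorem, with
$\cO(M)\subset\cO(Y)$, so it is of finite type over $B$ by the Artin--Tate lemma.

We have $(Y\times_MY)_\red=Y\times_\cH Y$, so \S\ref{descent} descends $Y\to\cH$
to a map $M\to\cH$ that is injective on geometric points. For an affine $S\to\cH$
of finite type over $B$, the map $Y\times_\cH S\to M\times_\cH S$ is a surjection
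of reduced affine schemes. Thus, $\cO(M\times_\cH S)$ is a submodule of the finite
$\cO(S)$-module $\cO(Y\times_\cH S)$, and $M\to\cH$ is finite.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a finite group and let $X\to B$ and $o$ be as in
{\upshape\S\ref{setting}}: either a pointed, connected variety over an
algebraically closed field of characteristic $p$, or a pointed, smooth, separated,
finitely presented family with geometrically connected fibers over an arbitrary
affine $\bF_p$-scheme. There is a sequence
\[
M_1\to M_2\to M_3\to\cdots
\]
of affine $B$-schemes of finite presentation, with finite, radicial transition
maps and with compatible maps to $\cH$, such that
\[
\textstyle\varinjlim_nM_n(S)\isomto\cH(S)
\qquad\text{for every quasi-compact, quasi-separated $B$-scheme $S$.}
\]
The perfections of the transition maps are closed immersions.
\end{thm}

\begin{proof}
The last assertion follows from the rest, because a finite, radicial map is a
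universal homeomorphism onto a closed subscheme. The rest is stable under base
change in $B$. By the limit formalism \cite[\S8, 9.7.7]{EGA}, we may therefore
assume that $k$ is countable in case (I) and that $\Lambda$ is finitely generated
over $\bF_p$ in case (II). Both sides of the desired bijection commute with
filtered direct limits of rings and satisfy descent for finite open covers. It is
therefore enough to consider affine $S$ of finite type over $B$.

For a chart $M$ and $q=p^m$, let $M^{(q)}$ be the base change of $M$ along the
$m$-th power of the Frobenius of $B$. The relative Frobenius $M\to M^{(q)}$ is a
finite universal homeomorphism, so, by \S\ref{descent}~(b), the scheme $M^{(q)}$
is again a chart. We make two claims.
\begin{enumerate}[label=(\roman*)]
\item Every map $S\to\cH$ factors through a chart.
\item Two maps $S\rightrightarrows M$ to a chart that agree in $\cH(S)$ become
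equal in some $M^{(q)}$.
\end{enumerate}
In (ii), the maps agree at geometric points, so they agree on $S_\red$. It then
suffices to take $q$ so large that the $q$-th power of the nilradical of $\cO(S)$
vanishes.

For (i), we apply Proposition~\ref{finite-maps} at the generic points of $S$ and
apply Lemma~\ref{quotient} to the disjoint union of the resulting finite maps. We
obtain a chart $M$ such that the image of the finite, radicial map
$M\times_\cH S\to S$ contains all the generic points. This map is then a
universal homeomorphism, so we get a $B$-morphism
\[
S_\perf\cong(M\times_\cH S)_\perf\to M.
\]
Since $\cO(M)$ is finitely presented over $\Lambda$, its map to
$\cO(S_\perf)=\varinjlim_{\mathrm{Frob}}\cO(S)$ factors through some term of the
limit. This says that, for some $q$, the composition $S_\perf\to M\to M^{(q)}$
factors through a $B$-morphism $S\to M^{(q)}$. The resulting element of $\cH(S)$
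agrees with the given one at geometric points, so the two are equal by
\S\ref{fiber-products}.

Applied to disjoint unions of two charts and to pairs of parallel arrows, (i) and
(ii) show that the category of charts, with morphisms over $\cH$, is filtered.
They also show that $\varinjlim_MM(S)\to\cH(S)$ is bijective. A morphism of charts
$M\to M'$ is radicial. It is also finite, because its graph embeds $M_\red$ as a
closed subscheme of $M\times_\cH M'$. Finally, $\Lambda$ is countable, so the
category of charts is essentially countable, and hence receives a cofinal functor
from the positive integers.
\end{proof}

\begin{cor}\label{affinization}
In the setting of Theorem~{\upshape\ref{main}}, for every quasi-compact,
quasi-separated $B$-scheme $S$,
\[
\cH(\cO(S))\isomto\cH(S).
\]
\end{cor}

\begin{proof}
The affine schemes $M_n$ have this property.
\end{proof}

\begin{eg}
For $X=\bA^1_k$ and $G=\bZ/p\bZ$, Artin--Schreier theory gives
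\[
\textstyle\cH(R)\cong xR[x]/\{f^p-f: f\in xR[x]\}
\cong\bigoplus_{i>0,\ p\nmid i}R_\perf.
\]
We may take $M_n=\bA^n$, with the transition maps
$(c_1,\dots,c_n)\mapsto(c_1^p,\dots,c_n^p,0)$. Frobenius cannot be avoided here:
$\cH$ has no nonzero tangent vectors, so a subfunctor that is represented by a
$k$-scheme of finite type has dimension $0$.
\end{eg}

\section{Fundamental groups in characteristic $p$}

We conclude with consequences for \'etale fundamental groups. Case (I) of
Theorem~\ref{main} gives the K\"unneth formula in \S\ref{sec-kunneth}, and case
(II) gives the purity theorem in \S\ref{sec-purity}.

\subsection{The K\"unneth formula beyond the proper case}\label{sec-kunneth}
Throughout this section, $k$ is an algebraically closed field of characteristic
$p$, and fundamental groups are formed with respect to compatible base points.
The following lemma accounts for all the failures of the formulas in question.

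\begin{lem}\label{artin-schreier}
For a connected $k$-variety $X$ and an $f\in\cO(X)\setminus k$, the additive map
\[
k\to H^1(X,\bZ/p\bZ),\qquad c\mapsto[cf]:=\text{the class of }z^p-z=cf,
\]
has a finite kernel.
\end{lem}

\begin{proof}
The function $f$ is nonconstant on some irreducible component of $X$; let $L$ be
the function field of this component. The classes $[cf]$ are pairwise distinct in
$H^1(k(f),\bZ/p\bZ)$, as one sees at the pole of $f$. Only finitely many of them
die in $L$, because the algebraic closure of $k(f)$ in $L$ is finite over $k(f)$.
\end{proof}

\begin{thm}\label{kunneth}
For connected $k$-varieties $X$ and $Y$, the map
\[
\pi_1(X\times Y)\to\pi_1(X)\times\pi_1(Y)
\]
is an isomorphism if and only if $\cO(X)=k$ or $\cO(Y)=k$.
\end{thm}

\begin{proof}
Suppose, say, that $\cO(Y)=k$. The map is surjective thanks to the inclusions of
the two factors. Let $\gamma$ be in its kernel and let
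$\rho\colon\pi_1(X\times Y)\to G$ be a continuous homomorphism to a finite group,
with the associated torsor $E$. We need to show that $\rho(\gamma)=1$.

Let $o$ be the base point of $X$ and let $Y'$ be the connected component of
$E|_{o\times Y}$ through the base point of $E$. By considering characteristic
polynomials for the finite \'etale map $Y'\to Y$, we see that $\cO(Y')$ is
integral over $k$. Since $Y'$ is reduced and connected, $\cO(Y')=k$. The torsor
$E|_{X\times Y'}$ has a tautological section along $o\times Y'$, so it gives an
element of $\cH(Y')$. By Corollary~\ref{affinization}, it is pulled back from $X$.
Thus, the restriction of $\rho$ to $\pi_1(X\times Y')$ factors through
$\pi_1(X)$. This subgroup is the preimage of $\pi_1(Y')\subset\pi_1(Y)$, so it
contains $\gamma$, and $\rho(\gamma)=1$.

Conversely, suppose that there are nonconstant $f\in\cO(X)$ and $g\in\cO(Y)$. If
the map were an isomorphism, then the class of $z^p-z=fg$ would be a sum of
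pullbacks from the two factors. Its restriction $[g(y)f]$ to $X\times\{y\}$ would
then be independent of $y\in Y(k)$. As $g$ takes infinitely many values, this
contradicts Lemma~\ref{artin-schreier}.
\end{proof}

\begin{thm}\label{base-change}
For a connected $k$-variety $X$ and an algebraically closed field
$K\supsetneq k$, the map $\pi_1(X_K)\to\pi_1(X)$ is an isomorphism if and only if
$\cO(X)=k$.
\end{thm}

\begin{proof}
The map is surjective because connected covers of $X$ stay connected over $K$.
Suppose that $\cO(X)=k$. Every torsor over $X_K$ under a finite group descends to
$X\times T$ for some integral $k$-variety $T$ with a map $\Spec(K)\to T$. By
Theorem~\ref{kunneth}, we have $\pi_1(X\times T)\cong\pi_1(X)\times\pi_1(T)$, and
$\pi_1(X_K)$ maps trivially to the second factor. Hence every finite quotient of
$\pi_1(X_K)$ factors through $\pi_1(X)$, and the map is injective.

Conversely, let $f\in\cO(X)\setminus k$ and $c\in K\setminus k$. The orbit of $c$
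under $\Aut(K/k)$ is infinite. By Lemma~\ref{artin-schreier} applied over $K$, the
class $[cf]\in H^1(X_K,\bZ/p\bZ)$ is not $\Aut(K/k)$-invariant, so it does not
come from $X$.
\end{proof}

\begin{cor}\label{simply-connected}
If $X$ is a connected $k$-variety with $H^1(X,\bZ/p\bZ)$ finite, for instance,
with $\pi_1(X)$ topologically finitely generated, then both maps
\eqref{intro-maps} are isomorphisms for all $Y$ and $K$. In particular, products
of simply connected $k$-varieties are simply connected, and a simply connected
$k$-variety stays simply connected over every algebraically closed extension
of~$k$.
\end{cor}

\begin{proof}
Lemma~\ref{artin-schreier} gives $\cO(X)=k$, so Theorems~\ref{kunneth}
and~\ref{base-change} apply.
\end{proof}

\begin{eg}
Let $H$ be the extension of an elliptic curve $C$ by $\bG_m$ that is given by a
nontorsion line bundle $L$ of degree $0$. Then
$\cO(H)=\bigoplus_{n\in\bZ}H^0(C,L^{\otimes n})=k$, so the theorems above apply to
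the nonproper variety $H$. The group law therefore induces a homomorphism
$\pi_1(H)\times\pi_1(H)\to\pi_1(H)$ that is the identity on each factor, so
$\pi_1(H)$ is commutative. The same argument applies to every smooth, connected
algebraic $k$-group without nonconstant functions.
\end{eg}

\subsection{Purity for the number of covers in a proper family}\label{sec-purity}
For a smooth, proper family, the functor $\cH$ is \'etale over the base, and
Theorem~\ref{main} restricts the way in which its points may disappear under
specialization.

\begin{thm}\label{purity}
Let $B$ be a Noetherian $\bF_p$-scheme, let $X\to B$ be smooth and proper with
geometrically connected fibers, and let $G$ be a finite group. For every $N\ge1$,
the set
\[
B_N:=\{b\in B:\ \#\Hom(\pi_1(X_{\overline b}),G)=N\}
\]
is locally closed and, for its reduced structure, the immersion $B_N\to B$ is
affine. In particular, $\overline{B_N}\setminus B_N$ is either empty or of pure
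codimension $1$ in $\overline{B_N}$.
\end{thm}

\begin{proof}
The last assertion follows from the rest by \cite[21.12.7]{EGA}. The rest is
\'etale local on $B$, so we assume that $B$ is affine and that $X$ has a section.

For a strictly Henselian local ring $R$ over $B$ with residue field $\kappa$, we
have $\cH(R)\cong\cH(\kappa)$ by \cite[Tag 0A48]{SP}. By \cite[X.1.8]{SGA1}, this
set does not change under separably closed extensions of $\kappa$. With
\S\ref{descent}~(a), a comparison of stalks shows that $\cH$ is the pullback of
its restriction to the small \'etale site of $B$. Thus, $\cH$ is an \'etale
algebraic space over $B$. By \S\ref{fiber-products}, it is separated, so it is a
scheme. Its geometric fiber at $b$ is $\Hom(\pi_1(X_{\overline b}),G)$.

The cardinality of the geometric fibers of a separated, \'etale map is lower
semicontinuous, and the map is finite wherever this cardinality is finite and
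constant. We may therefore replace $B$ by the reduced closed subscheme on which
the cardinality is at most $N$, so that $B_N$ is open. By Noetherian induction,
$\cH$ is now quasi-compact. By Theorem~\ref{main}, the identity of $\cH$ factors
through some $M_n$. A section of the separated map $M_n\to\cH$ is a closed
immersion, so $\cH$ is affine.

The $N$-tuples of pairwise distinct points form an open and closed subscheme of
the $N$-fold fiber power of $\cH$ over $B$. This affine scheme is a finite \'etale
cover of $B_N$, so $B_N$ is affine by Chevalley's theorem.
\end{proof}

\end{document}
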